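\documentclass[12pt, a4paper]{amsart}
\usepackage{amsmath, amssymb, amsthm, mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=2.9cm]{geometry}
\usepackage{hyperref}

\def\id{\operatorname{id}}
\def\diam{\operatorname{diam}}
\def\Tr{\operatorname{Tr}}
\def\Kt{\operatorname{K}}
\def\KKt{\operatorname{KK}}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\T}{\mathbb T}
\newcommand{\ep}{\varepsilon}
\newcommand{\hX}{\widehat X}
\newcommand{\hY}{\widehat Y}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thm2}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\begin{abstract}
The stable and unstable Ruelle algebras of a Smale space satisfy a $\KKt$-theoretic analogue of Spanier-Whitehead duality. We prove that it comes from a Spanier-Whitehead duality in the original sense, between two finite complexes determined by the dynamics, and that its fundamental class is induced by a flat Dirac operator. The link is a structure theorem: the stable and unstable groupoids of every irreducible Smale space are equivalent to free actions of $\R^n$. As applications, we answer Putnam's question on a spectral sequence from his homology to the $\Kt$-theory of the stable and unstable algebras, we show that these $\Kt$-groups are stationary inductive limits of finitely generated groups, and we obtain a Lefschetz formula for them.
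\end{abstract}

\title[KK-duality of Smale spaces is classical]{KK-duality of Smale spaces is classical Spanier-Whitehead duality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\section{Introduction}

Connes \cite[Chapter VI]{Connes} proposed duality in $\KKt$-theory as a defining feature of a noncommutative manifold. His model is a closed spin manifold, with the Dirac operator as fundamental class. Behind that model lies a stronger and older fact. The manifold and the Thom space of its normal bundle are Spanier-Whitehead dual \cite{Atiyah}, and the $\KKt$-duality is the image of this duality in stable homotopy. For noncommutative algebras, the name Spanier-Whitehead duality is used by analogy \cite{KP, KPW, KS}. In this paper we show that for Smale spaces it can be taken literally.

A Smale space $(X,\varphi)$ is a compact metric space with a hyperbolic homeomorphism, in the sense of Ruelle \cite{Ruelle}. Its stable and unstable equivalence relations give $C^*$-algebras $\mathcal S$ and $\mathcal U$, whose crossed products by $\varphi$ are the Ruelle algebras $\mathcal R^s$ and $\mathcal R^u$ \cite{Putnam_algebras, PS}. Kaminker, Putnam and Whittaker \cite{KPW} proved that $\mathcal R^s$ and $\mathcal R^u$ are $\KKt$-dual, with a fundamental class $\Delta\in\KKt_1(\mathcal R^s\otimes\mathcal R^u,\mathbb C)$ defined by an extension. Gerontogiannis, Whittaker and Zacharias \cite{GWZ} then represented $\Delta$ by a $\theta$-summable Fredholm module. Their aims were to understand the Ruelle algebras as noncommutative manifolds and to prepare for Lefschetz fixed point theorems.

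A second basic problem is to compute the $\Kt$-theory of $\mathcal S$ and $\mathcal U$. Putnam \cite{Putnam_Book} defined computable homology groups $H^s_*(X,\varphi)$ and $H^u_*(X,\varphi)$, and asked for a spectral sequence leading from them to $\Kt$-theory \cite[Question 8.4.1]{Putnam_Book}. Proietti and Yamashita found one when the stable sets are totally disconnected \cite{PY2}, and another when the unstable sets are \cite{PY3}. For general Smale spaces they proved that the $\Kt$-groups have finite rank, and left the comparison with homology open. We treat both problems with one construction.

\begin{thm2}[c.f. Theorems \ref{thm:structure}, \ref{thm:duality} and \ref{thm:K}]
Let $(X,\varphi)$ be an irreducible Smale space. There are an even integer $n$ and locally compact spaces $Y^s, Y^u\supset X$, each with a free action of $\R^n$ normalised by an extension of $\varphi$, with the following properties. Write $\hY^s,\hY^u$ for the mapping tori.
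\begin{enumerate}[(1)]
\item $\mathcal S$ and $\mathcal U$ are strongly Morita equivalent to $C_0(Y^s)\rtimes\R^n$ and $C_0(Y^u)\rtimes\R^n$. The Ruelle algebras are strongly Morita equivalent to crossed products of $C_0(\hY^s)$ and $C_0(\hY^u)$ by solvable Lie groups $\R^n\rtimes\R$.
\item The one-point compactifications of $\hY^s$ and $\hY^u$ have the stable shape of finite spectra, and are Spanier-Whitehead dual in $S^{2n+1}$.
\item Connes' Thom isomorphisms carry this duality to that of \cite{KPW}. In particular, they identify $\Delta$, up to sign, with the pull-back of the Dirac class of the flat cylinder $\R^{2n}\times\T$ along an explicit asymptotic morphism.
\item There is a convergent spectral sequence $H^s_p(X,\varphi)\otimes\Kt_q(\mathbb C)\Rightarrow\Kt_{p+q}(\mathcal U)$. The groups $\Kt_*(\mathcal U)$ are stationary inductive limits of finitely generated groups, and the periodic points of $\varphi$ are counted by a Lefschetz formula on $\Kt_*(\mathcal U)\otimes\Q$. The analogous statements hold for $\mathcal S$.
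\end{enumerate}
\end{thm2}

Part (1) says that, at the level of groupoids, every Smale space resembles the hull of a substitution tiling \cite{AP}, whose unstable sets are the orbits of a translation action. This holds although the unstable sets of $X$ are usually fractals and have no group acting on them. The price is that $Y^u$ is not compact, and that $n$ may be much larger than the dimension of $X$. Parts (1) and (2) give a new proof that the Ruelle algebras are $\KKt$-dual. We use the theorem of \cite{KPW} only to recognise our fundamental class as $\Delta$. Part (3) concerns the class $\Delta$, and we make no claim about summability of its representatives.

The key is a proper $\R^n$-valued cocycle on the unstable groupoid. For a Lipschitz function $\psi$ and unstably equivalent points $x,x'$, the Laurent series
\[
\sum_{i\in\Z}\mu^{-i}\big(\psi(\varphi^ix)-\psi(\varphi^ix')\big)
\]
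converges for $\mu$ slightly larger than $1$. It is additive in $(x,x')$, and $\varphi$ multiplies it by $\mu$. By analyticity and compactness, finitely many pairs $(\psi,\mu)$ detect all pairs of points at a given scale, and hence at every scale. Truncating the stable and unstable series embeds the suspension of $X$ in $\R^{2n}\times\T$. A Pontryagin-Thom construction at smaller and smaller scales then gives the duality.

Several ideas are borrowed. The series are of the Weierstrass type familiar from Assouad's embedding theorem \cite{Assouad}. Our proofs of duality and of the Lefschetz formula follow the pattern of Dold and Puppe \cite{DP}; see \cite{EmersonLef} for that pattern in $\KKt$-theory. The relation between asymptotic morphisms and shape is due to Dadarlat \cite{Dadarlat}. For an isolated invariant set in a manifold, the role of $Y^u$ is played by the unstable set, which carries the shape of the Conley index \cite{RS}, and part (2) corresponds to the duality of that index under time reversal \cite{McCord}. We use no ambient dynamics. To pass from the cohomology of $Y^u$ to Putnam's homology we rely on \cite{PY3, PY4}.

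The paper is arranged as follows. Section \ref{prelims} fixes notation and introduces approximate maps. Section \ref{sec:cocycles} constructs the cocycles and proves part (1). Section \ref{sec:collapse} defines the two duality maps, and Section \ref{sec:duality} proves parts (2) and (3). Section \ref{sec:K} proves part (4).

\section{Preliminaries}\label{prelims}

We follow the conventions of \cite[Section 2]{GWZ}, where the axioms of a Smale space and further details on its groupoids can be found.

\subsection{Smale spaces and their suspensions}

Throughout, $(X,\varphi)$ is an irreducible Smale space with metric $d$, constants $\ep_X>0$ and $\lambda>1$, and bracket $[\cdot,\cdot]$. Thus $\varphi$ contracts the local stable sets $X^s(x,\ep_X)$ by the factor $\lambda^{-1}$, and $\varphi^{-1}$ does the same to the local unstable sets. We fix $0<\ep\leq\ep_X/2$ so small that
\[
d(x,x')\leq\ep \quad\text{implies}\quad [x,x']\in X^s(x,\ep_X/2)\cap X^u(x',\ep_X/2).
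\]

It will be convenient to let time be continuous. Let $\hX$ be the quotient of $X\times\R$ by $(x,\tau+1)\sim(\varphi x,\tau)$. It has a flow $\varphi_t[x,\tau]=[x,\tau+t]$ and a projection $\pi:\hX\to\T=\R/\Z$, and we identify $X$ with $\pi^{-1}(0)$. We use the same notation for other mapping tori.

The \emph{crossing times} of $x\in\hX$ are the $r\in\R$ with $\varphi_rx\in X$. Points $x,x'$ in the same fibre of $\pi$ have the same crossing times, and for these we put $d_r(x,x')=d(\varphi_rx,\varphi_rx')$. We say that $x$ and $x'$ \emph{separate} at $r$ if $d_r(x,x')\geq\ep$. Define $a,b\in[0,\infty]$ by
\begin{align*}
a=a(x,x')&=\inf\{r\geq0: x,x'\text{ separate at }r\},\\
b=b(x,x')&=\inf\{r\geq0: x,x'\text{ separate at }-r\}.
\end{align*}
If $(-b,a)$ contains a crossing time $r$, we put $[x,x']=\varphi_{-r}[\varphi_rx,\varphi_rx']$. This is independent of $r$, because $\varphi$ commutes with the bracket.

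\begin{lemma}\label{lem:basic}
Let $C_0=\max\{\lambda\ep_X,\diam X\}$. For $x,x'$ in the same fibre and every crossing time $r$,
\begin{equation}\label{eq:distance}
d_r(x,x')\leq C_0(\lambda^{r-a}+\lambda^{-r-b}).
\end{equation}
If $[x,x']$ is defined, then
\begin{equation}\label{eq:bracket}
d_r([x,x'],x)\leq C_0\lambda^{-r-b}\quad\text{and}\quad d_r([x,x'],x')\leq C_0\lambda^{r-a}.
\end{equation}
\end{lemma}

\begin{proof}
For a crossing time $r_0\in(-b,a)$ we have $\varphi_{r_0}[x,x']\in X^s(\varphi_{r_0}x,\ep_X/2)$. Hence $d_r([x,x'],x)\leq\ep_X\lambda^{r_0-r}$ for $r\geq r_0$. Take $r_0=1-b$, or let $r_0\to-\infty$ if $b=\infty$. This gives the first bound in \eqref{eq:bracket} for $r>-b$, and for $r\leq-b$ that bound is trivial. The second is symmetric, and their sum is \eqref{eq:distance}. If $(-b,a)$ contains no crossing time, then \eqref{eq:distance} is trivial.
\end{proof}

In particular, distinct points of a fibre separate at some time, and $[x,x']=x$ when $b=\infty$. For points of one fibre we write $x\sim_ux'$ if $d_r(x,x')\to0$ as $r\to-\infty$, and $x\sim_sx'$ if this holds as $r\to+\infty$. By \eqref{eq:distance}, the convergence is then of order $\lambda^{-|r|}$.

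\subsection{Smale space C*-algebras and their KK-duality}\label{sec:KPW}

Fix disjoint periodic orbits $P$ and $Q$. The \'etale groupoid $G^u(P)$ is the relation $\sim_u$ on $X^s(P)$, where $X^s(P)$ has the topology generated by local stable sets. A basic neighbourhood of $(x,x')$ consists of the pairs $(\varphi^m[\varphi^{-m}x,\varphi^{-m}y],y)$, with $m$ large and $y$ near $x'$. The groupoid $G^s(Q)$ on $X^u(Q)$ is defined symmetrically. Both are amenable \cite{PS}. Their $C^*$-algebras are $\mathcal U$ and $\mathcal S$. The automorphisms $\alpha_u$ and $\alpha_s$ are given by composition with $\varphi^{-1}\times\varphi^{-1}$, and their crossed products are $\mathcal R^u$ and $\mathcal R^s$. The set $X^h(P,Q)=X^s(P)\cap X^u(Q)$ is dense in $X$.

We recall the $\Kt$-theory duality class $\widehat\Delta\in\Kt_1(\mathcal R^s\otimes\mathcal R^u)$ of \cite[Section 5]{KPW} in groupoid terms. Choose a finite partition of unity $(F_i)$ on $X$ and distinct points $g_i\in X^h(P,Q)$, with $F_i$ supported in a small ball about $g_i$. On these balls the charts
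\begin{equation}\label{eq:charts}
\chi_i(x)=([x,g_i],[g_i,x])\in X^u(Q)\times X^s(P)
\end{equation}
are open embeddings with disjoint images. The function with value $(F_i(x)F_j(x))^{1/2}$ on the arrow from $\chi_j(x)$ to $\chi_i(x)$, and zero elsewhere, is a projection $e\in\mathcal S\otimes\mathcal U$. The function with value
\begin{equation}\label{eq:KPWunitary}
(F_i(\varphi x)F_j(x))^{1/2}\quad\text{on the arrow of degree $(1,1)$ from $\chi_j(x)$ to $\chi_i(\varphi x)$,}
\end{equation}
and zero elsewhere, is a unitary in $e(\mathcal R^s\otimes\mathcal R^u)e$. Its class is $\widehat\Delta$. In \cite{KPW} this class is written using the unitary implementing $\alpha_s\otimes\alpha_u$, and the partial isometry between $e$ and $(\alpha_s\otimes\alpha_u)(e)$ that comes from the linear homotopy of partitions of unity.

\begin{thm}[{\cite[Theorem 1.1]{KPW}}]\label{thm:KPW}
The classes $\widehat\Delta$ and $\Delta$ form a $\KKt$-duality, that is, $\widehat\Delta\otimes_{\mathcal R^u}\Delta=1_{\mathcal R^s}$ and $\widehat\Delta\otimes_{\mathcal R^s}\Delta=-1_{\mathcal R^u}$.
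\end{thm}

As in any monoidal category, each class of a duality determines the other.

We shall also use the Thom classes of Connes \cite{ConnesThom} and Fack-Skandalis \cite{FS}. If $H$ is an iterated semidirect product of copies of $\R$ acting on a separable $C^*$-algebra $\mathcal B$, there is an invertible class in $\KKt_{\dim H}(\mathcal B\rtimes H,\mathcal B)$. It is natural for equivariant homomorphisms and equivariant Morita equivalences. Up to sign, it is multiplicative for product actions on tensor products. For $H=\R$ it is unchanged when the action is rescaled by a positive factor.

\subsection{Approximate maps}\label{sec:approx}

All locally compact spaces are second countable and Hausdorff. We write $\Omega^+$ for the one-point compactification of $\Omega$, with base point $\infty$ and some compatible metric. An open embedding $\Omega'\to\Omega$ gives a continuous \emph{collapse} $\Omega^+\to\Omega'^+$.

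\begin{definition}
An \emph{approximate map} $\Omega\rightsquigarrow\Omega'$ is a family of pointed, possibly discontinuous, functions $h_t:\Omega^+\to\Omega'^+$, defined for large real $t$, with the following property. For every $\epsilon>0$ there is $T$ such that each point of $(T,\infty)\times\Omega^+$ has a neighbourhood whose image under $(t,\omega)\mapsto h_t(\omega)$ has diameter less than $\epsilon$. Two families are identified if they are \emph{asymptotic}, meaning that their uniform distance tends to zero. A \emph{homotopy} is an approximate map $[0,1]\times\Omega\rightsquigarrow\Omega'$.
\end{definition}

Let $g:\Omega'^+\to\R^k$ be continuous and pointed. A partition of unity gives pointed maps $\Omega^+\to\R^k$, jointly continuous in $t$, that are asymptotic to $g\circ h_t$. This has two consequences.

First, $h$ defines an asymptotic morphism from $C_0(\Omega')$ to $C_0(\Omega)$. By \cite{CH} and nuclearity, it therefore has a class $[h]\in\KKt_0(C_0(\Omega'),C_0(\Omega))$.

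Second, if $g$ takes values in a finite polyhedron $M\subset\R^k$, we can retract the approximating maps onto $M$. The resulting homotopy class of maps $\Omega^+\to M$ is independent of large $t$ and natural in $M$. So $h$ defines a shape morphism \cite{MS}. By the \emph{stable shape category} we mean the category of pro-objects in the homotopy category of finite spectra, with the smash product. A compact pointed space gives an object of it, when written as an inverse limit of finite polyhedra.

Both constructions are homotopy invariant. They respect composition with continuous maps and products with identity maps. Our approximate maps will be described in the following way.

\begin{definition}
Let $\Gamma$ be locally compact, and let $p_t:\Gamma\to\Omega$ and $q_t:\Gamma\to\Omega'$ be jointly continuous, with $(t,\gamma)\mapsto(t,p_t\gamma)$ open. A family of pointed functions $h_t:\Omega^+\to\Omega'^+$ is \emph{presented} by $(p,q)$ if
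\begin{enumerate}
\item[(P1)] for each compact $K\subset\Omega'$ there is a compact $L\subset\Gamma$ with $h_t^{-1}(K)\subset p_t(L)$ for all large $t$;
\item[(P2)] $h_t\circ p_t$ and $q_t$ are asymptotic on each compact subset of $\Gamma$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{lem:presentation}
A family with a presentation is an approximate map. Two families with the same presentation are asymptotic.
\end{lemma}

\begin{proof}
Let $K$ be the set of points at distance at least $\epsilon$ from $\infty$. Choose $L$ as in (P1), and a compact neighbourhood $L'$ of $L$. For $t>T$, say, the inclusion in (P1) holds and $h_tp_t$ is $\epsilon$-close to $q_t$ on $L'$. By openness of $p$ and continuity of $q$, each point $(t,p_t\gamma)$ with $\gamma\in L$ has a neighbourhood whose image has diameter at most $3\epsilon$. These points form a closed subset of $(T,\infty)\times\Omega^+$, and on its complement $h$ is $\epsilon$-close to $\infty$.

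Given two families, choose $L$ to serve for both. On $p_t(L)$ they are close by (P2), and elsewhere both are close to $\infty$.
\end{proof}

\section{Linearising the duality: proper cocycles and Euclidean actions}\label{sec:cocycles}

In this section we construct the cocycles, estimate their truncations, and build the spaces $Y^s$ and $Y^u$. Everything rests on the following observation. Put $C_1=2\lambda^2C_0$.

\begin{lemma}\label{lem:Laurent}
There are $\mu_1,\dots,\mu_k\in(1,\lambda^{1/2})$ and $\delta>0$ such that every real sequence $(s_i)_{i\in\Z}$ with $|s_0|\geq\ep/2$ and $|s_i|\leq C_1\min\{1,\lambda^{i/2}\}$ satisfies
\[
\max_{1\leq j\leq k}\Big|\sum_{i\in\Z}s_i\mu_j^{-i}\Big|\geq\delta.
\]
\end{lemma}

\begin{proof}
These sequences form a compact set in the product topology. For each of them, $\sum s_i\mu^{-i}$ is a non-zero holomorphic function on $1<|\mu|<\lambda^{1/2}$, so it is non-zero at some $\mu\in(1,\lambda^{1/2})$. For fixed $\mu$ the sum depends continuously on the sequence. The lemma follows by compactness.
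\end{proof}

\subsection{The cocycles and their truncations}

Choose an $\ep/4$-dense subset of $X$ with an even number $l$ of points, and let $\psi:X\to\R^l$ list the distances to these points. We use the maximum norm on Euclidean spaces. Then $\psi$ is $1$-Lipschitz, and $|\psi(x)-\psi(x')|\geq\ep/2$ when $d(x,x')\geq\ep$. Put
\[
n=kl,\qquad \Psi=(\psi,\dots,\psi):X\to\R^n,\qquad A=\operatorname{diag}(\mu_1I_l,\dots,\mu_kI_l).
\]
With $\nu=\min_j\mu_j>1$ we have
\begin{equation}\label{eq:A}
\nu^r|v|\leq|A^rv|\leq\lambda^{r/2}|v|\qquad(r\geq0).
\end{equation}
On $\R^{2n}=\R^n\times\R^n$, whose points we write as $z=(z^+,z^-)$, we let $A$ act on both factors. Write $\Psi_r(x,x')=\Psi(\varphi_rx)-\Psi(\varphi_rx')$. With sums taken over crossing times, define
\begin{equation}\label{eq:cocycles}
\begin{split}
c^u(x,x')&=\sum_rA^{-r}\Psi_r(x,x')\qquad(x\sim_ux'),\\
c^s(x,x')&=\sum_rA^{r}\Psi_r(x,x')\qquad\ \ (x\sim_sx').
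\end{split}
\end{equation}
The series converge by \eqref{eq:distance} and \eqref{eq:A}. They are additive cocycles, and
\[
c^u(\varphi_tx,\varphi_tx')=A^tc^u(x,x'),\qquad c^s(\varphi_{-t}x,\varphi_{-t}x')=A^tc^s(x,x').
\]
Next, fix a continuous $\kappa:\R\to[0,1]$ that is $0$ on $(-\infty,-1]$ and $1$ on $[0,\infty)$. Define a continuous map $W=(W^+,W^-):\hX\to\R^{2n}$ by
\begin{equation}\label{eq:W}
W^+(x)=\sum_r\kappa(r)A^{-r}\Psi(\varphi_rx),\qquad W^-(x)=\sum_r\kappa(-r)A^{r}\Psi(\varphi_rx).
\end{equation}
Reversing time exchanges $c^u$ with $c^s$, $W^+$ with $W^-$, and $a$ with $b$. We will use the time-reversed forms of our statements without further comment.

\begin{lemma}\label{lem:lower}
Let $x\neq x'$ lie in the same fibre of $\hX$.
\begin{enumerate}[(i)]
\item If $a<\infty$ and $a\leq2b$, then $|A^a(W^+(x)-W^+(x'))|\geq\delta$.
\item If $b=\infty$, then $|A^aE|\geq\delta$ for every convex combination $E$ of $W^+(x)-W^+(x')$ and $c^u(x,x')$.
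\item If $x\sim_ux'$ and $N\in\R$ is the first time at which they separate, then $|A^Nc^u(x,x')|\geq\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a coordinate $\psi_0$ of $\psi$ whose values at $\varphi_ax$ and $\varphi_ax'$ differ by at least $\ep/2$. Put
\[
s_i=\kappa(a+i)\big(\psi_0(\varphi_{a+i}x)-\psi_0(\varphi_{a+i}x')\big).
\]
The sums in Lemma \ref{lem:Laurent} are coordinates of $A^a(W^+(x)-W^+(x'))$, so for (i) it suffices to check the hypotheses of that lemma. Clearly $|s_0|\geq\ep/2$ and $|s_i|\leq C_0$. If $i<0$ and $s_i\neq0$, then $a+i>-1$, and so $-b\leq-a/2<(i+1)/2$. Now \eqref{eq:distance} gives
\[
|s_i|\leq C_0(\lambda^i+\lambda^{1-b})\leq C_1\lambda^{i/2}.
\]
For (ii), replace $\kappa$ by $(1-\sigma)\kappa+\sigma$ with $\sigma\in[0,1]$. In this case \eqref{eq:distance} gives $|s_i|\leq C_0\lambda^i$ for all $i$. For (iii), apply (ii) to $\varphi_{N-1}x$ and $\varphi_{N-1}x'$.
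\end{proof}

Part (i), applied to the smaller of $a$ and $b$, shows that $(W,\pi)$ embeds $\hX$ in $\R^{2n}\times\T$. The next lemma says that at small scales this embedding is given by the two cocycles.

\begin{lemma}\label{lem:linear}
Suppose that $a(x,x'),b(x,x')\geq T\geq1$, and put $x_1=[x',x]$ and $x_2=[x,x']$. Then, with constants independent of $x$, $x'$ and $T$,
\[
W(x')-W(x)=\big(c^u(x_1,x),c^s(x_2,x)\big)+O(\lambda^{-T}),\qquad A^T(W(x')-W(x))=O(1).
\]
\end{lemma}

\begin{proof}
By \eqref{eq:bracket} we have $d_r(x',x_1)\leq C_0\lambda^{-r-T}$ and $d_r(x_1,x)\leq C_0\lambda^{r-T}$. The difference $W^+(x')-W^+(x)-c^u(x_1,x)$ equals
\[
\sum_{r>-1}\kappa(r)A^{-r}\Psi_r(x',x_1)-\sum_{r<0}(1-\kappa(r))A^{-r}\Psi_r(x_1,x),
\]
and both sums are $O(\lambda^{-T})$ by \eqref{eq:A}. The terms of $A^Tc^u(x_1,x)$ are bounded by $C_0\lambda^{(r-T)/2}$ for $r\leq T$ and by $C_0\nu^{T-r}$ for $r\geq T$. This gives the second estimate for $W^+$. The estimates for $W^-$ are symmetric.
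\end{proof}

From now on, $o(1)$ denotes a quantity that tends to zero as $t\to\infty$, uniformly in the other variables over the stated range.

\begin{lemma}\label{lem:glue}
Suppose that $x_1\sim_ux\sim_sx_2$, and that $|A^tc^u(x_1,x)|$ and $|A^tc^s(x_2,x)|$ are at most $2t$. If $t$ is large, then $a(x_1,x_2),b(x_1,x_2)\geq2t/3$, and $x'=[x_1,x_2]$ satisfies
\[
A^t(W(x')-W(x))=\big(A^tc^u(x_1,x),A^tc^s(x_2,x)\big)+o(1).
\]
\end{lemma}

\begin{proof}
If $x_1$ and $x$ first separate at $N\leq t$, then Lemma \ref{lem:lower}(iii) gives $\delta\leq2t\nu^{N-t}$. So they do not separate before time $t-O(\log t)$. Likewise, $x_2$ and $x$ do not separate after time $-t+O(\log t)$. By Lemma \ref{lem:basic} and the triangle inequality, no two of $x,x_1,x_2,x'$ separate in $[-2t/3,2t/3]$. The bracket axioms give $[x',x]=[x_1,x]=x_1$ and $[x,x']=[x,x_2]=x_2$. Apply Lemma \ref{lem:linear} with $T=2t/3$. After multiplication by $A^t$, the error is $O(\lambda^{t/2-2t/3})$.
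\end{proof}

\subsection{The Euclidean actions}

Let $G^u(P)$ act on $X^s(P)\times\R^n$ by
\[
(x',x)\cdot(x,v)=(x',v+c^u(x,x')).
\]
Let $Y^u$ be the orbit space, and write $x+v$ for the orbit of $(x,v)$. The group $\R^n$ acts on $Y^u$ by translation of $v$, and $\varphi(x+v)=\varphi x+Av$ defines a homeomorphism of $Y^u$. On its mapping torus $\hY^u$ we let $\R^n$ act by $[y,\tau]+v=[y+A^{-\tau}v,\tau]$. We define $Y^s$ and $\hY^s$ symmetrically, from $G^s(Q)$ and $c^s$. Then
\[
\varphi_t(y+v)=\varphi_ty+A^tv\ \text{ on }\hY^u,\qquad \varphi_{-t}(y+w)=\varphi_{-t}y+A^tw\ \text{ on }\hY^s.
\]
So translations and flow combine to actions of two solvable groups $H^u$ and $H^s$ of the form $\R^n\rtimes\R$.

\begin{thm}\label{thm:structure}
The space $Y^u$ is locally compact, Hausdorff and finite dimensional, and $\R^n$ acts freely on it. The groupoid $G^u(P)$ is $\varphi$-equivariantly equivalent to $Y^u\rtimes\R^n$. Consequently, there are strong Morita equivalences
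\[
\mathcal U\sim C_0(Y^u)\rtimes\R^n\qquad\text{and}\qquad\mathcal R^u\sim C_0(\hY^u)\rtimes H^u.
\]
The same holds in the stable case.
\end{thm}

\begin{proof}
The series for $c^u$ converges uniformly on each basic open set of $G^u(P)$, so the action on $X^s(P)\times\R^n$ is continuous. It is free because $G^u(P)$ is an equivalence relation.

To see that it is proper, let $(x_k,x_k')\in G^u(P)$ have bounded cocycle, with $x_k\to x$ and $x_k'\to x'$ in $X^s(P)$. By Lemma \ref{lem:lower}(iii), the first separation times of these pairs are bounded below. By \eqref{eq:distance}, there is $C$ with $d(\varphi^{-m}x_k,\varphi^{-m}x'_k)\leq C\lambda^{-m}$ for all $k$ and all $m\geq0$. Hence $x\sim_ux'$. Fix a large $m$. For large $k$, the point $\varphi^{-m}x_k$ lies in a small stable set of $\varphi^{-m}x$ and in a small unstable set of $\varphi^{-m}x_k'$. So $x_k=\varphi^m[\varphi^{-m}x,\varphi^{-m}x_k']$, which means that $(x_k,x_k')\to(x,x')$ in $G^u(P)$.

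It follows that $Y^u$ is locally compact and Hausdorff, and that the quotient map onto it is a local homeomorphism. It is finite dimensional because $X$ is. If $x+v=x+v'$, then $v'-v=c^u(x,x)=0$, so $\R^n$ acts freely.

The actions of $G^u(P)$ and $\R^n$ on $X^s(P)\times\R^n$ are free and proper, they commute, and their orbit spaces are $Y^u$ and $X^s(P)$. Thus $X^s(P)\times\R^n$ is an equivalence between $G^u(P)$ and $Y^u\rtimes\R^n$ in the sense of \cite{MRW}. The map $\varphi\times A$ makes it equivariant. This gives the first Morita equivalence, and also $\mathcal R^u\sim C_0(Y^u)\rtimes(\R^n\rtimes\Z)$. Finally, $\hY^u$ is the $H^u$-space induced from the $(\R^n\rtimes\Z)$-space $Y^u$, so Green's imprimitivity theorem \cite{Green} gives the second.
\end{proof}

Composing with the Thom classes, we obtain invertible elements
\begin{equation}\label{eq:Thom}
\mathbf t_s\in\KKt_1(\mathcal R^s,C_0(\hY^s)),\qquad\mathbf t_u\in\KKt_1(\mathcal R^u,C_0(\hY^u)).
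\end{equation}

Every $x\in X$ is unstably equivalent to some $x'\in X^s(P)$. We identify $x$ with the point $x'+c^u(x,x')$ of $Y^u$, which does not depend on $x'$. By Lemma \ref{lem:lower}(iii), this is injective. In this way $\hX$ lies equivariantly in both $\hY^u$ and $\hY^s$. For $x,x'\in\hX$ we have
\begin{equation}\label{eq:rule}
x+v=x'+v'\ \text{ in }\hY^u\quad\Longleftrightarrow\quad x'\sim_ux\ \text{ and }\ c^u(x',x)=v-v',
\end{equation}
and similarly in $\hY^s$. Let $B\subset\R^n$ be the open ball of radius $\delta/2$.

\begin{lemma}\label{lem:transversal}
The map $(x,u,w)\mapsto(x+w,x+u)$ from $\hX\times\R^{2n}$ to the fibre product $\hY^s\times_\T\hY^u$ is a local homeomorphism, and it is injective on $\hX\times B\times B$. The map $(x,u)\mapsto x+u$ from $\hX\times\R^n$ to $\hY^u$ is continuous, open and onto. Each compact subset of $\hY^u$ lies in $\{x+u:x\in\hX,\ |u|\leq R\}$ for some $R$.
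\end{lemma}

\begin{proof}
Using the flow, it suffices to work over $0\in\T$. For $x$ near a point $g\in X^h(P,Q)$, the first map lifts to
\[
(x,u,w)\mapsto\Big(\big([x,g],\,w+c^s(x,[x,g])\big),\ \big([g,x],\,u+c^u(x,[g,x])\big)\Big).
\]
The two cocycle terms are continuous in $x$, by uniform convergence. So the lift is an open embedding, by the local product structure, and the first map is a local homeomorphism.

Suppose that two points of $X\times B\times B$ have the same image, with $x\neq x'$. Then $|c^u(x,x')|<\delta$ and $|c^s(x,x')|<\delta$. By Lemma \ref{lem:lower}(iii), the first separation time is positive and the last is negative, which is absurd. So $x=x'$, and the two points agree by freeness. The remaining claims follow by projecting to $\hY^u$.
\end{proof}

\begin{remark}\label{rem:invariance}
Suppose that other choices lead to a cocycle with values in $\R^{n'}$ and to a space $Y'$. The direct sum of the two cocycles gives a space that is a principal $\R^{n'}$-bundle over $Y^u$ and a principal $\R^n$-bundle over $Y'$. Hence $Y^u\times\R^{n'}\cong Y'\times\R^n$. So the stable shape of $(Y^u)^+$, desuspended $n$ times, is an invariant of topological conjugacy.
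\end{remark}

\section{Linearising the duality: the two collapse maps}\label{sec:collapse}

A duality consists of an evaluation map to a sphere and a coevaluation map from a sphere. In this section we construct both.

\subsection{Intuition}

Replace $X$ for a moment by a single point. Then $Y^s$ and $Y^u$ are copies of $\R^n$, and the duality is the identity $S^n\wedge S^n=S^{2n}$. In general, Lemma \ref{lem:transversal} gives $X$ a tubular neighbourhood in $Y^s\times Y^u$, and projection to the normal coordinate is the evaluation.

For the coevaluation we would like to send $W(x)+(v,w)\in\R^{2n}$ to the pair $(x+v,x+w)$. This depends on the choice of $x$, for two reasons. First, $W$ only approximates the cocycles. Second, the point $x+v\in Y^u$ remembers the position of $x$ in its local stable set. We therefore apply $\varphi_t$ to the first entry and $\varphi_{-t}$ to the second. This contracts the second error. It also confines attention to points so close to $W(X)$ that Lemma \ref{lem:linear} makes the first error negligible. The result is an approximate map.

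\subsection{The evaluation}

By Lemma \ref{lem:transversal}, there is a continuous pointed map
\[
\theta:(\hY^s\times_\T\hY^u)^+\to(B\times B)^+,\qquad\theta(x+w,x+u)=(u,w)\quad(x\in\hX,\ u,w\in B),
\]
which sends all other points to $\infty$. Put $I=(-1/4,1/4)$. The local homeomorphism
\begin{equation}\label{eq:j}
j:\hX\times\R^{2n+1}\to\hY^s\times\hY^u,\qquad j(x,u,w,r)=(x+w,\varphi_r(x+u)),
\end{equation}
is injective on $\hX\times B\times B\times I$. Collapsing onto the image of this set and forgetting $x$ gives the \emph{evaluation}
\[
\widehat\theta:(\hY^s\times\hY^u)^+\to(B\times B\times I)^+\cong S^{2n+1}.
\]
Thus $\widehat\theta(y',y)=(\theta(y',\varphi_{-r}y),r)$ when $\pi(y)-\pi(y')$ is represented by $r\in I$.

\subsection{The coevaluation}

On $\Gamma=\hX\times\R^n\times\R^n$ define
\begin{equation}\label{eq:eta}
\begin{split}
p_t(x,v,w)&=\big(W(x)+A^{-t}(v,w),\,\pi(x)\big)\in\R^{2n}\times\T,\\
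q_t(x,v,w)&=(\varphi_tx+v,\,\varphi_{-t}x+w)\in\hY^u\times\hY^s.
\end{split}
\end{equation}
If $\omega=p_t(x,v,w)$ for some triple with $|v|,|w|\leq t$, choose one such triple and put $\eta_t(\omega)=q_t(x,v,w)$. Otherwise put $\eta_t(\omega)=\infty$.

\begin{prop}\label{prop:eta}
The family $\eta_t$ is presented by \eqref{eq:eta}. Hence it is an approximate map $\eta:\R^{2n}\times\T\rightsquigarrow\hY^u\times\hY^s$, independent of the chosen triples.
\end{prop}

\begin{proof}
The map $(t,\gamma)\mapsto(t,p_t\gamma)$ is open because $\pi$ is.

For (P1), suppose that $|v|,|w|\leq t$ and that $q_t(x,v,w)$ lies in a fixed compact set. By Lemma \ref{lem:transversal} we can write
\[
q_t(x,v,w)=(\varphi_tx_1+v_1,\,\varphi_{-t}x_2+w_2),\qquad|v_1|,|w_2|\leq R.
\]
For any such expression, \eqref{eq:rule} gives $A^tc^u(x_1,x)=v-v_1$ and $A^tc^s(x_2,x)=w-w_2$. So Lemma \ref{lem:glue} yields $a(x_1,x_2),b(x_1,x_2)\geq2t/3$ and
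\begin{equation}\label{eq:representative}
p_t(x,v,w)=p_t\big([x_1,x_2],\,v_1+o(1),\,w_2+o(1)\big).
\end{equation}
This proves (P1).

For (P2), let $p_t(x,v,w)=p_t(x',v',w')$ with $|v|,|w|\leq t$ and $|v'|,|w'|\leq R$. Then
\[
A^t(W(x')-W(x))=(v-v',w-w')
\]
has norm at most $2t$. Lemma \ref{lem:lower}(i), applied to the smaller of $a(x,x')$ and $b(x,x')$, shows that both are at least $t-O(\log t)\geq2t/3$. Put $x_1=[x',x]$. Lemma \ref{lem:linear} gives $A^tc^u(x_1,x)=v-v'+o(1)$, and so
\[
\varphi_tx+v=\varphi_tx_1+v'+o(1).
\]
By \eqref{eq:bracket}, the distance between $\varphi_tx_1$ and $\varphi_tx'$ in $\hX$ is $o(1)$. Addition is uniformly continuous on compact subsets of $\hX\times\R^n$, so the distance between $\varphi_tx+v$ and $\varphi_tx'+v'$ is $o(1)$. The second coordinate is symmetric.
\end{proof}

To make the domain a sphere, choose a smooth open embedding $\iota:\R^{2n}\times\T\to\R^{2n+1}$ whose derivative along $\{0\}\times\T$ is a contractible loop in $GL^+(2n+1,\R)$. This can be arranged by twisting a tubular neighbourhood of a circle with a loop in $SO(2n)$. Let $\iota^!:S^{2n+1}\to(\R^{2n}\times\T)^+$ be the collapse. The \emph{coevaluation} is $\widehat\eta=\eta\circ\iota^!$.

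\section{Linearising the duality: the fundamental class}\label{sec:duality}

We can now state the central result of the paper. Let $[\mathcal D]\in\KKt_1(C_0(\R^{2n}\times\T),\mathbb C)$ be the class of the Dirac operator of the flat cylinder.

\begin{thm}\label{thm:duality}
In the stable shape category, $(\hY^s)^+$ and $(\hY^u)^+$ are isomorphic to finite spectra, and
\[
\widehat\theta:(\hY^s)^+\wedge(\hY^u)^+\to S^{2n+1}
\]
is a Spanier-Whitehead duality with coevaluation $\pm\widehat\eta$. With the flip of tensor factors understood, the fundamental class of \cite{KPW} is
\[
\Delta=\pm\,(\mathbf t_s\otimes\mathbf t_u)\otimes_{C_0(\hY^s\times\hY^u)}[\eta]\otimes_{C_0(\R^{2n}\times\T)}[\mathcal D].
\]
\end{thm}

The proof takes two lemmas. The first is the duality identity in a form that is fibred over the circle, which we also need in Section \ref{sec:K}. Define
\begin{equation}\label{eq:zeta}
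\begin{gathered}
\zeta_t:(\R^{2n}\times\hY^u)^+\to(\hY^u\times B\times B)^+,\\
\zeta_t(z,y)=(y_1,\theta(y',y)),\quad\text{where }(y_1,y')=\eta_t(z,\pi(y)+t).
\end{gathered}
\end{equation}
Here and below, a value is $\infty$ whenever its formula does not give a point of the target.

\begin{lemma}\label{lem:zigzag}
The family $\zeta_t$ is an approximate map, homotopic to $(z,y)\mapsto(\varphi_{2t}y,z)$. Throughout the homotopy, points over $\tau\in\T$ are sent to points over $\tau+2t$ or to $\infty$.
\end{lemma}

\begin{proof}
The idea is that $\zeta_t$ takes a small unstable set, flows it for time $t$ and embeds it by $W$. We first shorten the time to zero, and then replace $W$ by the cocycle.

For $\rho\in[-1,1]$ put $s=t\max\{\rho,0\}$ and $\sigma=\max\{-\rho,0\}$. Thus $0\leq s\leq t$, and at least one of $s,\sigma$ is zero. On $\Gamma=[-1,1]\times\hX\times B\times\R^n\times B$ define
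\begin{align*}
p_t(\rho,x,u,v,w)&=\big(\rho,\ (1-\sigma)W(\varphi_sx)-\sigma(u,0)+(A^{s-2t}v,A^{-s}w),\ x+u\big),\\
q_t(\rho,x,u,v,w)&=(\varphi_{2t}x+v,\,u,\,w).
\end{align*}
These take values in $[-1,1]\times\R^{2n}\times\hY^u$ and $\hY^u\times B\times B$. The map $(t,\gamma)\mapsto(t,p_t\gamma)$ is open, by Lemma \ref{lem:transversal}. Define $h_t(p_t\gamma)=q_t\gamma$ by choosing a preimage $\gamma$ with $|v|\leq t$, and let $h_t$ be $\infty$ where there is none. We show that $h$ is presented by $(p,q)$, and then identify its two ends.

\emph{Step 1: an estimate.} Let $\gamma=(\rho,x,u,v,w)$ and $\gamma'=(\rho,x',u',v',w')$, with $x'\sim_ux$. Put
\[
E=(1-\sigma)\big(W(\varphi_sx')-W(\varphi_sx)\big)+\sigma\big(c^u(x',x),0\big).
\]
By \eqref{eq:rule}, the equation $p_t\gamma=p_t\gamma'$ is equivalent to
\begin{equation}\label{eq:same}
u-u'=c^u(x',x),\qquad v-v'=A^{2t-s}E^+,\qquad w-w'=A^sE^-.
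\end{equation}
Let $N\leq\infty$ be the first time at which $x$ and $x'$ separate. We claim that if $N\geq2t-O(\log t)$, then
\begin{equation}\label{eq:E}
A^{2t-s}E^+=A^{2t}c^u(x',x)+o(1),\qquad A^sE^-=o(1).
\end{equation}
Indeed, the pair $\varphi_sx,\varphi_sx'$ has $b=\infty$ and $a=N-s\geq T$, where $T=\frac23(2t-s)$. Lemma \ref{lem:linear} gives $E=(A^sc^u(x',x),0)+O(\lambda^{-T})$. Since $s\leq2t-s$, the errors in \eqref{eq:E} are $O(\lambda^{(2t-s)/2-T})=O(\lambda^{-t/6})$.

\emph{Step 2: property} (P1). Suppose that $|v|\leq t$ and that $q_t\gamma$ lies in a fixed compact set. Then $u,w$ lie in a compact subset of $B$, and $\varphi_{2t}x+v=\varphi_{2t}x'+v_1$ with $x'\in\hX$ and $|v_1|\leq R$. So $A^{2t}c^u(x',x)=v-v_1$, and Lemma \ref{lem:lower}(iii) gives $N\geq2t-O(\log t)$. Define $u',v',w'$ by \eqref{eq:same}. By \eqref{eq:E} we have $(u',v',w')=(u,v_1,w)+o(1)$. Hence $\gamma'$ lies in a fixed compact subset of $\Gamma$, and $p_t\gamma'=p_t\gamma$.

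\emph{Step 3: property} (P2). Suppose that $p_t\gamma=p_t\gamma'$, where $|v|\leq t$ and $\gamma'$ lies in a fixed compact set. If $x=x'$ then $\gamma=\gamma'$, so let $x\neq x'$. Since $|c^u(x',x)|=|u-u'|<\delta$, Lemma \ref{lem:lower}(iii) gives $N>0$. Let $a,b$ be the numbers attached to the pair $\varphi_sx,\varphi_sx'$.

We claim that $b=\infty$. Otherwise $b\leq s-N<s$, so that $s>0$ and $\sigma=0$. If $b\leq2a$, then Lemma \ref{lem:lower}(i) gives
\[
\delta\leq|A^bE^-|\leq|A^sE^-|=|w-w'|<\delta.
\]
If $b>2a$, then $a<t/2$, and the same lemma gives
\[
\delta\leq|A^aE^+|=|A^{a+s-2t}(v-v')|\leq2t\nu^{-t/2}.
\]
Both are impossible for large $t$, which proves the claim.

Now $a=N-s$, and Lemma \ref{lem:lower}(ii) gives $\delta\leq|A^{N-2t}(v-v')|$. Hence $N\geq2t-O(\log t)$. By \eqref{eq:same} and \eqref{eq:E},
\[
A^{2t}c^u(x',x)=v-v'+o(1),\qquad w-w'=o(1),\qquad u-u'=O(t\nu^{-2t}).
\]
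The first relation says that $\varphi_{2t}x+v=\varphi_{2t}x'+v'+o(1)$. This proves (P2). By Lemma \ref{lem:presentation}, $h$ is a homotopy of approximate maps.

\emph{Step 4: the end $\rho=1$.} Here $p_t\gamma=(W(\varphi_tx)+A^{-t}(v,w),\,x+u)$. We check that $\zeta$ has the same presentation. On compact subsets of $\Gamma$, Proposition \ref{prop:eta} shows that the pair $(y_1,y')$ in \eqref{eq:zeta} is asymptotic to $(\varphi_{2t}x+v,\,x+w)$. Since $\theta$ is continuous and $\theta(x+w,x+u)=(u,w)$, we get (P2).

For (P1), let $\zeta_t(z,y)$ lie in a fixed compact set. Then $y'=x_0+w$ and $y=x_0+u$, with $x_0\in\hX$ and $u,w$ in a compact subset of $B$. Also $y_1=\varphi_tx_1+v_1$ with $|v_1|\leq R$. Put $x=\varphi_{-t}[x_1,\varphi_tx_0]$. By \eqref{eq:representative},
\[
z=W(\varphi_tx)+A^{-t}(v_1+o(1),\,w+o(1)).
\]
By \eqref{eq:bracket}, $c^u(\varphi_tx,\varphi_tx_0)$ is bounded. So $c^u(x,x_0)=o(1)$ and $y=x+u+o(1)$. This proves (P1).

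\emph{Step 5: the end $\rho=-1$.} Here $p_t\gamma=((A^{-2t}v-u,w),\,x+u)$. Consider the continuous pointed maps
\[
k_t(z,y)=\big(\varphi_{2t}(y+z^+),\,-z^+,\,z^-\big).
\]
We have $k_tp_t\gamma=(\varphi_{2t}x+v,\,u-A^{-2t}v,\,w)$, which gives (P2). If $\varphi_{2t}(y+z^+)=\varphi_{2t}x+v$ with $|v|\leq R$, then $(z,y)$ is the image under $p_t$ of $(x,\,A^{-2t}v-z^+,\,v,\,z^-)$, which gives (P1).

So $\zeta$ is homotopic to $k$. Finally, deform $y+z^+$ linearly to $y$. Since $n$ is even, $-\id$ is isotopic to the identity of $B$, and this removes the sign. The statement about fibres is clear from the formulas.
\end{proof}

The second lemma identifies the $\Kt$-theory duality class. Let $\beta$ be the Bott generator of $\Kt^1(B\times B\times I)\cong\Kt^1(\R^{2n+1})$. The $\Kt$-theory of spaces is taken with compact supports.

\begin{lemma}\label{lem:Kclass}
The equivalence $\mathbf t_s\otimes\mathbf t_u$ takes $\widehat\Delta$ to $\pm\widehat\theta^*(\beta)\in\Kt^1(\hY^s\times\hY^u)$.
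\end{lemma}

\begin{proof}
Put $H=H^s\times H^u$, $\Omega=\hY^s\times\hY^u$ and $\Sigma=X^u(Q)\times X^s(P)$. Map $\Sigma$ and $X$ into $\Omega$, the latter diagonally. By the proof of Theorem \ref{thm:structure} and Lemma \ref{lem:transversal}, the action map $H\times(X\sqcup\Sigma)\to\Omega$ is a local homeomorphism. So the pull-back $\mathcal L$ of the groupoid $\Omega\rtimes H$ to $X\sqcup\Sigma$ is \'etale. The set $\Sigma$ meets every orbit of $\mathcal L$, and the reduction to $\Sigma$ is $(G^s(Q)\rtimes\Z)\times(G^u(P)\rtimes\Z)$. Therefore $\Kt_1(C^*(\mathcal L))=\Kt_1(\mathcal R^s\otimes\mathcal R^u)$.

The element $(\varphi_1,\varphi_1)$ generates a closed subgroup $\Z\subset H$ that preserves $X$. So $X\rtimes\Z$ is an open subgroupoid of $\mathcal L$, and we have homomorphisms
\begin{equation}\label{eq:chain}
C^*(\Z)\to C(X)\rtimes\Z\to C^*(\mathcal L).
\end{equation}
The points $x$ and $\chi_i(x)$ of \eqref{eq:charts} differ in $\Omega$ by a unique translation. Let $V\in C_c(\mathcal L)$ take the value $F_i(x)^{1/2}$ on the corresponding arrow from $x$ to $\chi_i(x)$, and vanish elsewhere. Then $V^*V=1_X$ and $VV^*=e$. (This $V$ is a groupoid form of the basic isometries of \cite{GWZ}.) If $\mathsf u$ generates $C^*(\Z)$, then $V\mathsf uV^*$ is the unitary \eqref{eq:KPWunitary}. So $\widehat\Delta$ is the image under \eqref{eq:chain} of a generator of $\Kt_1(C^*(\Z))\cong\Z$.

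Each of the groupoids $\Z$, $X\rtimes\Z$ and $\mathcal L$ comes with a homomorphism to $H$, and so acts on the product of its unit space with $H$. These actions are free and proper and commute with $H$. Their orbit spaces are $H/\Z$, $H\times_\Z X$ and $\Omega$. The maps \eqref{eq:chain} lift to $H$-equivariant homomorphisms between the $C^*$-algebras of the three action groupoids. Taking crossed products by $H$ returns \eqref{eq:chain}, tensored with the compact operators on $L^2(H)$.

Under the Morita equivalences with the orbit spaces, the first lift is the pull-back along the proper map $H\times_\Z X\to H/\Z$. The second is the push-forward along the local homeomorphism $H\times_\Z X\to\Omega$. The Thom classes for $H$ are natural and invertible, and $\dim H$ is even. Hence $\mathbf t_s\otimes\mathbf t_u$ takes $\widehat\Delta$ to the image of a generator under
\[
\Kt^1(H/\Z)\to\Kt^1(H\times_\Z X)\to\Kt^1(\Omega).
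\]
Each element of $H$ is uniquely of the form $(w,\varphi_ru)\cdot(\varphi_\tau,\varphi_\tau)$, with $u,w$ translations. In these coordinates $H/\Z=\T\times\R^{2n+1}$ and $H\times_\Z X=\hX\times\R^{2n+1}$, and the two maps of spaces are $\pi\times\id$ and the map $j$ of \eqref{eq:j}. The generators of $\Kt^1(\T\times\R^{2n+1})$ are $\pm1\otimes\beta$. Their pull-backs are supported in $\hX\times B\times B\times I$, where $j$ is injective and the push-forward is extension by zero. The result is $\pm\widehat\theta^*(\beta)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:duality}]
The composite $(\id\wedge\widehat\theta)\circ(\eta_t\wedge\id)$ is
\[
(z,\tau,y)\mapsto\big(\zeta_t(z,\varphi_{-r}y),\,r\big),\qquad\text{where $r\in I$ represents }\pi(y)+t-\tau.
\]
By Lemma \ref{lem:zigzag}, it is homotopic to $(z,\tau,y)\mapsto(\varphi_{2t-r}y,z,r)$. Using the flow, this is homotopic to $(z,\tau,y)\mapsto(y,z,r)$. After precomposing with $\iota^!$ we obtain
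\[
(\omega,y)\mapsto\big(y,\ \iota_{\pi(y)+t}^!(\omega)\big),
\]
where $\iota_\tau^!$ is the collapse for the embedding $\iota_\tau(z,r)=\iota(z,\tau-r)$ of $B\times B\times I$ in $\R^{2n+1}$. A loop of such embeddings deforms to its loop of derivatives at the origin. So by our choice of $\iota$, the loop $\tau\mapsto\iota^!_\tau$ is homotopic to a constant loop at a map of degree $\pm1$. We conclude that
\[
(\id\wedge\widehat\theta)\circ(\widehat\eta\wedge\id):S^{2n+1}\wedge(\hY^u)^+\to(\hY^u)^+\wedge S^{2n+1}
\]
is homotopic, as an approximate map, to the flip followed by a map of degree $\pm1$ on the sphere.

Now reverse time. This exchanges the two factors of $\eta$, and replaces $j$ by $(x,u,w,r)\mapsto(\varphi_{-r}(x+w),x+u)$. On $\hX\times B\times B\times I$ the two versions of $j$ are joined by the open embeddings $(\varphi_{-\sigma r}(x+w),\varphi_{(1-\sigma)r}(x+u))$, so they give homotopic evaluations. Hence the other composite $(\widehat\theta\wedge\id)\circ(\id\wedge\widehat\eta)$ is also homotopic to the flip up to sign.

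By Subsection \ref{sec:approx}, these identities hold in the stable shape category and in $\KKt$-theory. Adjust the sign of $\widehat\eta$ so that one of the two duality identities holds exactly. The composite in the other is then idempotent. It is also invertible, so it is the identity. Thus $\widehat\theta$ and $\pm\widehat\eta$ form a duality in both categories.

For finiteness, write $(\hY^s)^+$ and $(\hY^u)^+$ as inverse limits of finite polyhedra. Up to homotopy, $\widehat\theta$ factors through $Z'\wedge Z$, where $Z'$ and $Z$ are terms of the two systems. By the duality identity, the identity of $(\hY^u)^+$ factors stably through $Z$. Idempotents split in the homotopy category of finite spectra, because a bounded below spectrum with finitely generated total homology is finite. So $(\hY^u)^+$ is isomorphic to a finite spectrum, and likewise $(\hY^s)^+$.

Finally, the Dirac class of $\R^{2n+1}$ is inverse to $\beta$ up to sign, and it restricts along $\iota$ to $\pm[\mathcal D]$. So the $\Kt$-homology class dual to $\widehat\theta^*(\beta)$ is $\pm[\eta]\otimes[\mathcal D]$. Transport this duality by the equivalences \eqref{eq:Thom}. By Lemma \ref{lem:Kclass}, its $\Kt$-theory class becomes $\pm\widehat\Delta$. By Theorem \ref{thm:KPW} and uniqueness of the dual class, its $\Kt$-homology class becomes $\pm\Delta$.
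\end{proof}

\section{Homology, K-theory and the Lefschetz formula}\label{sec:K}

We now return from the mapping tori to their fibres, and so from the Ruelle algebras to $\mathcal S$ and $\mathcal U$.

\begin{thm}\label{thm:K}
Let $(X,\varphi)$ be an irreducible Smale space.
\begin{enumerate}[(1)]
\item There are isomorphisms $\Kt_i(\mathcal U)\cong\Kt^i(Y^u)$ and $H^s_p(X,\varphi)\cong H^{n-p}_c(Y^u;\Z)$. There is a spectral sequence
\[
E^2_{pq}=H^s_p(X,\varphi)\otimes\Kt_q(\mathbb C)\ \Longrightarrow\ \Kt_{p+q}(\mathcal U),
\]
with finitely many non-zero columns.
\item Each group $\Kt_i(\mathcal U)$ has a finitely generated subgroup $G_i$, mapped into itself by $\alpha_u^{-1}$, such that $\Kt_i(\mathcal U)=\varinjlim(G_i,\alpha_u^{-1})$. In particular, it has finite rank and finite torsion.
\item For every $m\geq1$,
\[
\#\{x\in X:\varphi^mx=x\}=\Tr\big(\alpha_u^{-m}\mid\Kt_0(\mathcal U)\otimes\Q\big)-\Tr\big(\alpha_u^{-m}\mid\Kt_1(\mathcal U)\otimes\Q\big).
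\]
\end{enumerate}
The same holds with $\mathcal S$, $Y^s$, $H^u_*$ and $\alpha_s$ in place of $\mathcal U$, $Y^u$, $H^s_*$ and $\alpha_u^{-1}$.
\end{thm}

Only part (1) uses results from the literature on groupoid homology. We need two theorems of Proietti and Yamashita about the Crainic-Moerdijk homology $H_*(G;\Z)$ of an \'etale groupoid $G$.
\begin{enumerate}[(a)]
\item For a non-wandering Smale space, $H^s_p(X,\varphi)\cong H_p(G;\Z)$, where $G$ is the unstable relation reduced to a transversal \cite[Theorem A]{PY3}.
\item Let $G$ be the \'etale reduction to a transversal of a locally compact principal groupoid over $Y$, whose range map is an oriented bundle with fibre $\R^n$. Then $H_p(G;\Z)\cong H_c^{n-p}(Y;\Z)$ \cite[Theorem B]{PY4}.
\end{enumerate}

For parts (2) and (3) we take $t=m/2$ with $m$ a large integer, and restrict to single fibres. This gives
\[
\eta^{(m)}=\eta_t(\,\cdot\,,t):S^{2n}\to(Y^u)^+\wedge(Y^s)^+,\qquad\theta:(Y^s)^+\wedge(Y^u)^+\to S^{2n}.
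\]
As in Subsection \ref{sec:approx}, the composite of $\eta^{(m)}$ with any fixed map to a finite polyhedron defines a homotopy class once $m$ is large. Lemma \ref{lem:zigzag}, restricted to the fibre over $0$, says the following. For each pointed map $g$ from $(Y^u)^+$ to a finite polyhedron and all large $m$,
\begin{equation}\label{eq:discrete}
(g\wedge\theta)\circ(\eta^{(m)}\wedge\id)\ \simeq\ \big((g\circ\varphi^m)\wedge\id\big)\circ\mathrm{flip}\qquad\text{on }S^{2n}\wedge(Y^u)^+.
\end{equation}

\begin{lemma}\label{lem:degree}
For large $m$, the degree of $\theta\circ\mathrm{flip}\circ\eta^{(m)}:S^{2n}\to S^{2n}$ is the number of fixed points of $\varphi^m$.
\end{lemma}

\begin{proof}
Let $x_*$ range over the fixed points of $\varphi_m$ in the fibre of $\hX$ over $t=m/2$. These correspond bijectively to the fixed points of $\varphi^m$ in $X$. Any two of them separate at some time in $[-t,t]$. So by Lemma \ref{lem:lower}(i), the boxes $W(x_*)+A^{-t}(B\times B)$ are pairwise disjoint. Let $f_m:S^{2n}\to(B\times B)^+$ be the map $z\mapsto A^t(z-W(x_*))$ on each box, and $\infty$ elsewhere. Its degree is the number of boxes. We show that $\theta\circ\mathrm{flip}\circ\eta^{(m)}$ is asymptotic to $f_m$.

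First let $z=W(x_*)+A^{-t}(v,w)$, with $(v,w)$ in a fixed compact subset of $B\times B$. We have $\varphi_tx_*=\varphi_{-t}x_*$, so Proposition \ref{prop:eta} shows that the value of our map at $z$ is $(v,w)+o(1)$.

Conversely, suppose that its value $(v,w)$ at some $z$ lies in a fixed compact subset of $B\times B$. Then $\eta^{(m)}(z)=(x_0+v,x_0+w)$ for some $x_0\in X$. Put $x_1=\varphi_{-t}x_0$, $x_2=\varphi_tx_0=\varphi_mx_1$ and $x'=[x_1,x_2]$. By \eqref{eq:representative}, the distance between $x_1$ and $x_2$ is $o(1)$, and
\[
z=W(x')+A^{-t}(v+o(1),\,w+o(1)).
\]
By shadowing and expansiveness \cite[Section 7.3]{Ruelle}, there is a fixed point $x_*$ of $\varphi_m$ with $d_r(x_*,x_1)=o(1)$ for $0\leq r\leq m$. Then $d_r(x_*,x_2)=o(1)$ for $-m\leq r\leq0$. By \eqref{eq:bracket}, the points $x'$ and $x_*$ do not separate in $[-m,m]$. Lemma \ref{lem:linear} with $T=2t$ now gives $A^t(W(x')-W(x_*))=O(\nu^{-t})$. Hence $f_m(z)=(v,w)+o(1)$.

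At all remaining points both maps are close to $\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:K}]
(1) Since $n$ is even, Theorem \ref{thm:structure} and the Thom isomorphism give $\Kt_i(\mathcal U)\cong\Kt^i(Y^u)$. Under this isomorphism $\alpha_u^{-1}$ corresponds to $\varphi^*$, because $A$ rescales each coordinate of $\R^n$ by a positive factor.

The groupoid $G^u(P)$ is the reduction of the principal groupoid $Y^u\rtimes\R^n$ to the transversal $X^s(P)$. So (a) and (b) give $H_p^s(X,\varphi)\cong H_c^{n-p}(Y^u;\Z)$. The space $(Y^u)^+$ is finite dimensional, and hence an inverse limit of finite polyhedra of bounded dimension. The direct limit of their reduced Atiyah-Hirzebruch spectral sequences, reindexed by $p\mapsto n-p$, is the required spectral sequence.

(2) Up to homotopy, $\theta$ factors through $f'\wedge f$, where $f:(Y^u)^+\to Z$ and $f':(Y^s)^+\to Z'$ are maps to finite polyhedra. Any $\xi\in\Kt^i(Y^u)$ is pulled back along some map $g$ to a finite polyhedron. For large $m$, the left side of \eqref{eq:discrete} factors up to homotopy through $\id\wedge f$. Therefore
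\[
(\varphi^m)^*\xi\in f^*\widetilde{\Kt}{}^i(Z)\qquad\text{for all sufficiently large }m.
\]
Let $G_i$ consist of the $\xi$ for which this holds for all $m\geq0$. It is a subgroup of the finitely generated group $f^*\widetilde{\Kt}{}^i(Z)$. It is mapped into itself by $\varphi^*$, and some power of $\varphi^*$ takes any given class into it. This proves (2). The same argument applies to $H^*_c(Y^u;\Z)$ and $H^*_c(Y^s;\Z)$.

(3) By the last sentence, $H_c^*(Y^u;\Q)$ and $H_c^*(Y^s;\Q)$ are finite dimensional. So for large $m$, the map $\eta^{(m)}$ defines a bilinear pairing $\langle\cdot,\cdot\rangle_m$ between them. Write the pull-back under $\theta$ of the generator of $H^{2n}(S^{2n})$ as $\sum_i\xi_i'\otimes\xi_i$, with homogeneous factors. By \eqref{eq:discrete},
\[
(\varphi^m)^*\xi=\sum_i\langle\xi,\xi_i'\rangle_m\,\xi_i.
\]
The degrees of $\xi_i$ and $\xi_i'$ add up to $2n$, so they have the same parity. Hence
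\[
\sum_p(-1)^p\Tr\big((\varphi^m)^*\mid H^p_c(Y^u;\Q)\big)=\sum_i(-1)^{\deg\xi_i}\langle\xi_i,\xi_i'\rangle_m=\deg(\theta\circ\mathrm{flip}\circ\eta^{(m)}).
\]
Lemma \ref{lem:degree} and the Chern character of $Y^u$ now give (3) for large $m$.

For all $m\geq1$, each side of (3) is a fixed integer combination of $m$-th powers of non-zero complex numbers. For the left side this follows from Manning's formula \cite{Manning}; see \cite[Chapter 6]{Putnam_Book} for Smale spaces. Two such sequences that agree for large $m$ agree for all $m\geq1$. The stable case follows by reversing time.
\end{proof}

\begin{remark}
A non-wandering Smale space is a finite disjoint union of irreducible ones, and the statements are immediate for components that are single periodic orbits. So Theorem \ref{thm:K} answers \cite[Question 8.4.1]{Putnam_Book} for all non-wandering Smale spaces. The spectral sequence cannot be replaced by an integral isomorphism, in view of Deeley's example from flat manifolds \cite{Deeley}. Like any Atiyah-Hirzebruch spectral sequence it degenerates rationally, in agreement with the result of \cite{PYChern} for totally disconnected stable sets. Its first possibly non-zero differential is the integral Steenrod operation $Sq^3$ of the space $Y^u$, which by Remark \ref{rem:invariance} does not depend on our choices.
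\end{remark}

\begin{thebibliography}{99}

\bibitem{AP}
J. E. Anderson, I. F. Putnam; Topological invariants for substitution tilings and their associated $C^*$-algebras, \textit{Erg. Th. Dyn. Sys.} \textbf{18} (1998), 509--537.

\bibitem{Assouad}
P. Assouad; Plongements lipschitziens dans $\R^n$, \textit{Bull. Soc. Math. France} \textbf{111} (1983), 429--448.

\bibitem{Atiyah}
M. F. Atiyah; Thom complexes, \textit{Proc. London Math. Soc.} \textbf{11} (1961), 291--310.

\bibitem{ConnesThom}
A. Connes; An analogue of the Thom isomorphism for crossed products of a $C^*$-algebra by an action of $\R$, \textit{Adv. Math.} \textbf{39} (1981), 31--55.

\bibitem{Connes}
A. Connes; \textit{Noncommutative Geometry}, Academic Press, San Diego, 1994.

\bibitem{CH}
A. Connes, N. Higson; D\'eformations, morphismes asymptotiques et $\Kt$-th\'eorie bivariante, \textit{C. R. Acad. Sci. Paris S\'er. I Math.} \textbf{311} (1990), 101--106.

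\bibitem{Dadarlat}
M. Dadarlat; Shape theory and asymptotic morphisms for $C^*$-algebras, \textit{Duke Math. J.} \textbf{73} (1994), 687--711.

\bibitem{Deeley}
R. J. Deeley; A counterexample to the HK-conjecture that is principal, \textit{Erg. Th. Dyn. Sys.} \textbf{43} (2023), 1829--1846.

\bibitem{DP}
A. Dold, D. Puppe; Duality, trace, and transfer, \textit{Proceedings of the International Conference on Geometric Topology (Warsaw, 1978)}, PWN (1980), 81--102.

\bibitem{EmersonLef}
H. Emerson; Lefschetz numbers for $C^*$-algebras, \textit{Canad. Math. Bull.} \textbf{54} (2011), 82--99.

\bibitem{FS}
T. Fack, G. Skandalis; Connes' analogue of the Thom isomorphism for the Kasparov groups, \textit{Invent. Math.} \textbf{64} (1981), 7--14.

\bibitem{GWZ}
D. M. Gerontogiannis, M. F. Whittaker, J. Zacharias; A geometric representative for the fundamental class in KK-duality of Smale spaces, arXiv preprint (2022).

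\bibitem{Green}
P. Green; The local structure of twisted covariance algebras, \textit{Acta Math.} \textbf{140} (1978), 191--250.

\bibitem{KP}
J. Kaminker, I. F. Putnam; $\Kt$-theoretic duality for shifts of finite type, \textit{Comm. Math. Phys.} \textbf{187} (1997), 509--522.

\bibitem{KPW}
J. Kaminker, I. F. Putnam, M. F. Whittaker; $\Kt$-theoretic duality for hyperbolic dynamical systems, \textit{J. Reine Angew. Math.} \textbf{730} (2017), 263--299.

\bibitem{KS}
J. Kaminker, C. L. Schochet; Spanier-Whitehead $\Kt$-duality for $C^*$-algebras, \textit{J. Topol. Anal.} \textbf{11} (2019), 21--52.

\bibitem{Manning}
A. Manning; Axiom A diffeomorphisms have rational zeta functions, \textit{Bull. London Math. Soc.} \textbf{3} (1971), 215--220.

\bibitem{MS}
S. Marde\v{s}i\'c, J. Segal; \textit{Shape Theory}, North-Holland, Amsterdam, 1982.

\bibitem{McCord}
C. McCord; Poincar\'e-Lefschetz duality for the homology Conley index, \textit{Trans. Amer. Math. Soc.} \textbf{329} (1992), 233--252.

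\bibitem{MRW}
P. S. Muhly, J. N. Renault, D. P. Williams; Equivalence and isomorphism for groupoid $C^*$-algebras, \textit{J. Operator Th.} \textbf{17} (1987), 3--22.

\bibitem{PY2}
V. Proietti, M. Yamashita; Homology and K-theory of dynamical systems II. Smale spaces with totally disconnected transversal, arXiv:2104.10938.

\bibitem{PY3}
V. Proietti, M. Yamashita; Homology and K-theory of dynamical systems III. Beyond stably disconnected Smale spaces, arXiv:2207.03118.

\bibitem{PY4}
V. Proietti, M. Yamashita; Homology and K-theory of dynamical systems IV. Further structural results on groupoid homology, arXiv:2310.09928.

\bibitem{PYChern}
V. Proietti, M. Yamashita; Chern character for torsion-free ample groupoids, arXiv:2509.07663.

\bibitem{Putnam_algebras}
I. F. Putnam; $C^*$-algebras from Smale spaces, \textit{Canad. J. Math.} \textbf{48} (1996), 175--195.

\bibitem{Putnam_Book}
I. F. Putnam; A Homology Theory for Smale Spaces, \textit{Mem. Amer. Math. Soc.} \textbf{232} (2014), no. 1094.

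\bibitem{PS}
I. F. Putnam, J. Spielberg; The structure of $C^*$-algebras associated with hyperbolic dynamical systems, \textit{J. Funct. Anal.} \textbf{163} (1999), 279--299.

\bibitem{RS}
J. W. Robbin, D. Salamon; Dynamical systems, shape theory and the Conley index, \textit{Erg. Th. Dyn. Sys.} \textbf{8}$^*$ (1988), 375--393.

\bibitem{Ruelle}
D. Ruelle; \textit{Thermodynamic Formalism}, Cambridge Univ. Press, Cambridge, 2004.

\end{thebibliography}
\end{document}
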